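\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theo}{Theorem}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Global current-vortex sheets in three dimensions]{Global regularity for current-vortex sheets and free boundaries in three dimensional ideal magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Global solutions to interface problems in ideal incompressible magnetohydrodynamics are known in two space dimensions, where a constant magnetic field stabilizes the interface. In three dimensions such a field does not act on transverse modes, and the Kelvin-Helmholtz instability occurs arbitrarily close to the equilibrium. We prove that small, decaying, analytic perturbations nevertheless generate global solutions, both for two fluids with the same Alfv\'en speed and for one fluid bounded by a vacuum. The radius of analyticity stays bounded from below, and the interface splits into two travelling waves. In a homogeneous fluid the sheets are, for all times, limits of smooth layers. The proof adapts the global Cauchy-Kowalewski method of Chemin, Gallagher and Paicu to a radius of analyticity which depends on the position along the field.
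\end{abstract}

\maketitle

\section{Introduction}

This paper deals with two ideal, incompressible, perfectly conducting fluids which fill $\R^3$ and are separated by a moving surface. Writing $x=(x',x_3)$, they occupy the domains $\Omega_1(t)=\{x_3<h(t,x')\}$ and $\Omega_2(t)=\{x_3>h(t,x')\}$, and obey
$$
(MHD)\quad
\begin{cases}
\rho_j(\partial_tu+u\cdot\nabla u)-B\cdot\nabla B+\nabla P=0&\text{in }\Omega_j(t),\\
\partial_tB+u\cdot\nabla B-B\cdot\nabla u=0,\quad \dive u=\dive B=0&\text{in }\Omega_j(t),\\
\partial_th=u\cdot N,\quad B\cdot N=0&\text{on both sides of the interface},\\
P\text{ is continuous}&\text{across the interface}.
\end{cases}
$$
Here $P$ is the total pressure and $N=(-\nabla'h,1)$. The tangential components of $u$ and $B$ may jump, and the interface is called a current-vortex sheet. The constant densities satisfy $\rho_1>0$, $\rho_2\geq0$, and we normalize them by $\rho_1+\rho_2=1$. When $\rho_2=0$, the upper domain is a vacuum with no magnetic field. All conditions concerning the second fluid are then dropped, and $P=0$ on the interface.

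We consider the equilibria in which the fields are parallel and the Alfv\'en speed is the same, say $1$, on both sides:
\begin{equation}\label{equil}
h=0,\qquad u=0,\qquad B=\beta_je_1\ \text{ in }\Omega_j,\qquad \beta_j^2=\rho_j .
\end{equation}
The signs of the $\beta_j$ are free, so the sheet across which the field reverses is included. We set $b=B/\beta_j$ in $\Omega_j$. Our aim is to solve $(MHD)$ for all times near \eqref{equil}.

\subsection{Review of known results on magnetohydrodynamic interfaces}

We first recall why the local theory in Sobolev spaces does not apply near \eqref{equil}. We then turn to the results which are global in time.

\subsubsection{Linear stability and local wellposedness}
Take a flat sheet between two constant states $(u^{(j)},B^{(j)})$. By the classical computation of Syrovatskii \cite{syro}, the mode with horizontal wave vector $k$ has no exponential growth if and only if
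\begin{equation}\label{syro}
\rho_1\rho_2\bigl((u^{(1)}-u^{(2)})\cdot k\bigr)^2\leq (B^{(1)}\cdot k)^2+(B^{(2)}\cdot k)^2 .
\end{equation}
Otherwise it grows at a rate proportional to $|k|$. For the nonlinear problem, Coulombel, Morando, Secchi and Trebeschi \cite{cmst} obtained a priori estimates under a stronger condition. Sun, Wang and Zhang \cite{swz} proved local wellposedness in Sobolev spaces when \eqref{syro} is strict for all $k\neq0$. For analytic data, Pierre \cite{pierre} constructed local solutions by a Cauchy-Kowalewski theorem, as had been done for vortex sheets in \cite{ssbf}. For one fluid and a vacuum with no field, local wellposedness holds under the Taylor sign condition (Gu and Wang \cite{guwang}), and can fail without it (Hao and Luo \cite{haoluo}).

In two dimensions the state \eqref{equil} satisfies \eqref{syro} strictly. In three dimensions both sides of \eqref{syro} vanish for $k=e_2$, and an arbitrarily small jump of the second component of $u$ violates the condition. The Taylor condition is degenerate as well, since $P$ is constant.

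\subsubsection{Global results using the structure of the nonlinear term}
In the absence of an interface, Bardos, Sulem and Sulem \cite{bss} proved that a constant magnetic field is globally stable under small localized perturbations; see also \cite{cailei0,hxy,weizhang}. The reason is that the two families of Alfv\'en waves travel in opposite directions, and that neither interacts with itself. These theorems require the gradient of the perturbation to be small, so they give no information on sheets or thin layers.

With an interface, Wang and Xin \cite{wangxin} constructed global solutions in the presence of resistivity and surface tension. For the ideal system, Cai and Lei \cite{cailei} proved the global stability of two dimensional current-vortex sheets, and Cai \cite{cai} recently treated the two dimensional plasma-vacuum problem. These are the works closest to ours. To our knowledge, no such theorem has been proved for the ideal system in three dimensions.

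\subsection{Statement of the main results}
For $\delta>0$ and $j\in\{1,2\}$, we define a complex neighbourhood of the lower or upper half space by
$$
U_j^\delta=\bigl\{x\in\C^3\ /\ \max_k|\mathrm{Im}\,x_k|<\delta,\ \ (-1)^j\,\mathrm{Re}\,x_3>-\delta\bigr\}.
$$
We write $\jb x=(1+|x|^2)^{1/2}$. Data $(h_0,u_0,B_0)$ are called \emph{compatible} if $u_0$ and $B_0$ are divergence free in each fluid, $B_0$ is tangent to the interface on both sides, and $u_0\cdot N$ has no jump.

\begin{theo}\label{th1}
Let $a\in\,]1,3/2[$ and $\delta\in\,]0,1]$. There are positive constants $\e_0$, $R_1$ and $C$, depending only on $a$ and $\delta$, such that the following holds for $\e\leq\e_0$. Let $(h_0,u_0,B_0)$ be real, compatible data. Assume that $h_0$ extends holomorphically to $\{\max_k|\mathrm{Im}\,x_k|<\delta\}$, that the restrictions of $u_0$ and $b_0$ to $\Omega_j(0)$ extend holomorphically to $U_j^\delta$, and that the extensions satisfy
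$$
|h_0|\leq\e,\qquad |u_0(x)|+|b_0(x)-e_1|\leq\e\jb{\mathrm{Re}\,x}^{-a}.
$$
Then $(MHD)$ has a global classical solution with these data. It is real analytic in $x$ up to the interface in each fluid, and for all $t\geq0$ and $\alpha\in\N^2$,
\begin{equation}\label{mainbound}
|u\pm(b-e_1)|\leq C\e\jb{x\pm te_1}^{-a},\qquad |\partial^\alpha_{x'}h|\leq C\e\,|\alpha|!\,R_1^{-|\alpha|}.
\end{equation}
Moreover, there are two bounded functions $h_\pm$ such that
\begin{equation}\label{scat}
|h(t,x')-h_+(x_1+t,x_2)-h_-(x_1-t,x_2)|\leq C\e^2\jb t^{1-a}.
\end{equation}
\end{theo}

The second result shows that these discontinuous solutions are limits of smooth ones, with no restriction on time.

\begin{theo}\label{th2}
Assume that $\rho_1=\rho_2$ and $\beta_1=\beta_2$. If $\e_0$ is small enough, the solution $(u,B)$ of Theorem \ref{th1} is the limit in $L^1_{loc}([0,\infty[\times\R^3)$ of global solutions of the ideal equations without interface. These solutions are real analytic on $\R^3$ at each time, and satisfy the first bound in \eqref{mainbound} uniformly.
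\end{theo}

{\bf Remarks}
\begin{itemize}
\item The data may violate the stability condition. Let $\rho_2>0$ and $\varphi=e^{-|x|^2}$. Take $h_0=0$, $b_0=e_1$, and for $u_0$ a small multiple of $\mathrm{sgn}(x_3)(-\partial_2\varphi,\partial_1\varphi,0)$. Then \eqref{syro} fails for $k=e_2$ at every point of the interface where $x_1\neq0$. This is why we work with analytic data.

\item Both theorems follow from Theorem \ref{th3} below, which only needs analyticity along the magnetic surfaces. Across them the fields may be merely bounded, so any number of sheets is allowed. Uniqueness is obtained in the ball in which the solution is constructed.

\item The equality of the Alfv\'en speeds is essential to the argument. For general states the surface waves have their own speeds and interact with themselves, see \cite{alihunter}. We make no claim about that case.

\item The main idea comes from Chemin, Gallagher and Paicu \cite{cgp}, who build on \cite{chemin}: a lost derivative is paid for by a decrease of the radius of analyticity, at a rate which is integrable in time. Here the solution does not decay in time, and the radius has to depend on the position. The function which measures its decrease is akin to the ghost weight of Alinhac \cite{alinhac}, and the separation of the two families is used as in \cite{bss}. The point to be checked is that the pressure, which is nonlocal, respects such a radius.

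\item Coordinates whose level surfaces move with the fluid are used for compressible vortex sheets in \cite{cs}. For the three dimensional Euler equations, a counterpart of Theorem \ref{th2} which is local in time is proved in \cite{efm}, where a layer is also viewed as a superposition of sheets.
\end{itemize}

\section{Structure of the proof}

\subsection{Reduction to a problem in magnetic coordinates}\label{reduction}
We introduce the perturbations of the Els\"asser variables and two transport operators,
$$
z_\pm=u\pm(b-e_1),\qquad L_\pm=\partial_t\pm\partial_1 .
$$
In each fluid the equations read $L_\mp z_\pm+z_\mp\cdot\nabla z_\pm+\rho_j^{-1}\nabla P=0$. We change variables by
$$
x=\Psi(t,y)=(y',y_3+H(t,y)),
$$
and ask that all the surfaces $y_3=\text{constant}$ move with the fluid and be tangent to $b$. The interface is $\{y_3=0\}$. From now on $\rho$ and $\beta$ denote the functions of $y_3$ equal to $\rho_1,\beta_1$ for $y_3<0$ and to $\rho_2,\beta_2$ for $y_3>0$. A prime refers to the first two variables or components. We set
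$$
K=\nabla H,\qquad J=1+K_3,\qquad \cM f=(Jf',\,f_3-f'\cdot K'),\qquad \zeta_\pm=\cM(z_\pm\circ\Psi).
$$
Thus $\cM=J(D\Psi)^{-1}$, and $\zeta_\pm$ are the Piola transforms of $z_\pm$. The condition on the surfaces becomes $L_\pm H=\zeta_{\pm,3}$. The nonlinear terms will involve the matrix
$$
A=\cM(D\Psi)^{-T}=\begin{pmatrix}J\Id&-K'\\-K'^{\,T}&J^{-1}(1+|K'|^2)\end{pmatrix}
$$
and the vector fields $F_\pm=(F_\pm',F_3)$ given by
\begin{equation}\label{defF}
\begin{split}
F'_\pm&=\sum_{j=1}^2\partial_j\bigl(J^{-1}\zeta_{\mp,j}\,\zeta_\pm'\bigr),\\
F_3&=J^{-1}\bigl(\zeta_-'\cdot\nabla'\zeta_{+,3}+\zeta_+'\cdot\nabla'\zeta_{-,3}\bigr)+J^{-2}\sum_{j,k=1}^2\zeta_{-,j}\,\zeta_{+,k}\,\partial_jK_k .
\end{split}
\end{equation}
Three facts about \eqref{defF} will be used. Each term contains one factor from each family. Each term contains a single derivative of $(\zeta_+,\zeta_-,K)$, which is tangential. Finally $\dive F_+=\dive F_-$, whatever $\zeta_\pm$ and $K$ are.

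To express the pressure, let $\Q=\nabla\Delta^{-1}\dive$ on $\R^3$. Let $y^*=(y',-y_3)$ and $\Sigma G(y)=(G'(y^*),-G_3(y^*))$, and define
\begin{equation}\label{defR}
\cR G=(1-\rho)\,\Q(G+\Sigma G)+\Q\bigl(\rho G-\Sigma(\rho G)\bigr).
\end{equation}
This operator solves the flat transmission problem, in the following sense.

\begin{lemma}\label{lemR}
Let $3<p<\infty$. The operator $\cR$ is bounded on $L^p(\R^3)$, uniformly in the densities, and $\dive(\cR G-G)=0$ in $\R^3$. The field $\cR G$ is curl free in every open slab on which $\rho$ is constant. One has $\rho\,\cR G=\nabla P$ for a continuous function $P$, which vanishes for $y_3\geq0$ if $\rho_2=0$.
\end{lemma}

We fix once and for all $\nu=(1+a)/2$, so that $1<\nu<a$, and an exponent $p<\infty$ such that
\begin{equation}\label{defp}
p(a-\nu)>3\qquad\text{and}\qquad a+\nu<3(1-1/p).
\end{equation}
This is possible since $a+\nu<3$. The system to be solved on $\R^+\times\R^3$ is
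$$
(S)\quad
\begin{cases}
L_\mp\zeta_\pm+F_\pm+AE=0,\\
\dive\zeta_\pm=0,\qquad L_\pm H=\zeta_{\pm,3},\\
E=-\cR\bigl(F_++(A-\Id)E\bigr),\qquad E(t)\in L^p(\R^3).
\end{cases}
$$
The unknown $E$ stands for $\rho^{-1}\nabla_yP$. We check in Section \ref{physical} that $(S)$ implies $(MHD)$.

To treat sheets and layers together, we fix an open set $I\subset\R$, possibly empty, on which $\rho$ is locally constant, and a length $\ell\in\,]0,1/4]$. For $\alpha\in\N^3$ we put
$$
\partial^\alpha=\partial_1^{\alpha_1}\partial_2^{\alpha_2}(\ell\partial_3)^{\alpha_3}.
$$
\emph{If $\alpha_3=0$, the distribution $\partial^\alpha f$ is considered on $\R^3$. If $\alpha_3>0$, it is considered only on $\R^2\times I$.} With this convention, we define
$$
|f|_{R,s}=\sup_\alpha\frac{R^{|\alpha|}}{|\alpha|!}\,\bigl\|\jb y^s\partial^\alpha f\bigr\|_{L^\infty}.
$$
The norm of a vector or a matrix is the largest of the norms of its entries. The general result is the following one.

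\begin{theo}\label{th3}
Let $a\in\,]1,3/2[$ and $R\in\,]0,1]$. There are positive constants $\e_0$, $R_1$ and $C$, which depend on $a$ and $R$ but not on the densities, on $I$ or on $\ell$, such that the following holds. Let $H_0$ be Lipschitz on $\R^3$, and assume that
\begin{gather}
\dive\zeta_\pm^0=0\ \text{ in }\R^3,\qquad 2\partial_1H_0=\zeta^0_{+,3}-\zeta^0_{-,3},\label{constraint}\\
\|H_0\|_{L^\infty}+|\nabla H_0|_{R,0}+|\zeta^0_+|_{R,a}+|\zeta^0_-|_{R,a}\leq\e\leq\e_0.\label{small}
\end{gather}
Then $(S)$ has a global solution with data $(H_0,\zeta_\pm^0)$, and for $t\geq0$,
\begin{gather}
\|H(t)\|_{L^\infty}+|\nabla H(t)|_{R_1,0}+|\zeta_\pm(t,\cdot\mp te_1)|_{R_1,a}\leq C\e,\qquad |E(t)|_{R_1,0}\leq C\e^2,\label{bound3}\\
|L_\mp\zeta_\pm|\leq C\e^2\jb t^{-a}\bigl(\jb{y+te_1}^{-\nu}+\jb{y-te_1}^{-\nu}\bigr).\label{source3}
\end{gather}
In particular $\zeta_\pm(t,\cdot\mp te_1)$ converges in $L^\infty$ as $t\to\infty$, at the rate $\e^2t^{1-a}$.
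\end{theo}

\subsection{Definition of the functional setting}

\subsubsection{A model problem}
The choice of norms is best explained on the system
$$
L_-\phi_+=\phi_+\partial_2\phi_-,\qquad L_+\phi_-=-\phi_-\partial_2\phi_+ .
$$
On functions of $(t,y_2)$ it is elliptic where $\phi_+\phi_->0$, so the loss of a derivative is real. Following \cite{cgp}, one would bound the derivatives of order $n$ by $n!\,e^{n\theta(t)}$ and recover the lost factor $n$ from
\begin{equation}\label{gain}
\int_0^tn\,\dot\theta(s)\,e^{n\theta(s)}\,ds\leq e^{n\theta(t)} .
\end{equation}
This requires $\dot\theta$ to dominate $\|\phi_\pm(t)\|_{L^\infty}$. Since these norms do not decay, the radius $e^{-\theta}$ cannot stay bounded from below.

However, \eqref{gain} is only needed along characteristics. Suppose that $\phi_\pm$ and its derivatives carry the weight $\jb{y_1\pm t}^{-a}$. The right-hand side of the equation for $\phi_+$ then carries the additional weight $\jb{y_1-t}^{-a}$, which is integrable along the characteristics of $L_-$. It is therefore enough to find a bounded function $\theta(t,y_1)$ such that $L_\pm\theta\geq\jb{y_1\pm t}^{-a}$ for both signs. The sum of a function of $t+y_1$ and a function of $t-y_1$ will do.

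\subsubsection{Weights and norms}
We define
$$
\Theta(s)=\int_{-\infty}^s\jb{s'}^{-\nu}ds',\qquad \theta(t,y)=\Theta(t+y_1)+\Theta(t-y_1),\qquad \sigma=\sigma_0e^{-\theta},
$$
where $\sigma_0\in\,]0,1]$ will be chosen small. With $\theta_*=2\Theta(+\infty)$, we have
\begin{equation}\label{theta}
0\leq\theta\leq\theta_*,\qquad|\nabla\theta|\leq1,\qquad L_\pm\theta=2\jb{y_1\pm t}^{-\nu}.
\end{equation}

\begin{defi}
Let $w$ be a positive function of $(t,y)$, and let $k\in\{0,1\}$. We denote by $\|f\|_{w,k}$ the smallest constant $M$ such that, for every $\alpha$ and with $n=|\alpha|$,
$$
|\partial^\alpha f(t,y)|\leq M\,w(t,y)\,n!\,(n+1)^{k-3}\,\sigma(t,y)^{-n}\quad\text{almost everywhere}.
$$
\end{defi}

The corresponding spaces are Banach spaces, and $k$ counts the lost derivatives. To define the weights, let $r_\pm=\jb{y\pm te_1}$, and let $r_{\min}$ and $r_{\max}$ be the smaller and the larger of these two numbers. We set
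$$
w_\pm=r_\pm^{-a},\qquad\omega=r_{\min}^{-\nu}\,r_{\max}^{-a}.
$$
The weight $w_\pm$ is that of $\zeta_\pm$, and $\omega$ is that of the pressure gradient. We have $L_\mp w_\pm=0$. Since $\nu<a$, we also have $\omega\leq r_\pm^{-a}r_\mp^{-\nu}$ for both signs. Hence, by \eqref{theta},
\begin{equation}\label{weights}
w_\pm\leq L_\pm\theta,\qquad w_+w_-\leq\omega\leq w_\pm L_\mp\theta .
\end{equation}
From $|r_+-r_-|\leq2t\leq r_++r_-$ we get, for both signs,
\begin{equation}\label{rmax}
C^{-1}r_{\max}\leq\jb t+r_\pm\leq Cr_{\max}.
\end{equation}
The pressure will be estimated in the space $Y$ with norm
$$
\|G\|_Y=\|G\|_{\omega,1}+\esssup_{t\geq0}\|\omega^{-1}G(t)\|_{L^p(\R^3)} .
$$
By \eqref{defp}, the function $\omega^{-1}w_+w_-=r_{\min}^{\nu-a}$ is bounded in $L^p(\R^3)$ uniformly in time. Therefore
\begin{equation}\label{embed}
\|G\|_Y\leq C\|G\|_{w_+w_-,1}.
\end{equation}

Unless otherwise stated, constants depend only on $a$, $R$ and $\sigma_0$. The norms obey the following rules.

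\begin{lemma}\label{lemprod}
For all weights $w$ and $w'$, for $k\in\{0,1\}$ and $j\in\{1,2\}$,
$$
\|fg\|_{ww',k}\leq C\|f\|_{w,0}\|g\|_{w',k}\qquad\text{and}\qquad\|\partial_jf\|_{w,1}\leq C\|f\|_{w,0}.
$$
\end{lemma}

\subsection{Main steps of the proof}
Theorem \ref{th3} rests on two propositions. The first is the counterpart of \eqref{gain}: integration along a characteristic gains one derivative.

\begin{prop}\label{propgain}
Let $L$ be one of the operators $L_\pm$, and let $w$ be a weight such that $Lw=0$. If $Lf=g$ and $f|_{t=0}=0$, then
$$
\|f\|_{w,0}\leq C\|g\|_{wL\theta,1}.
$$
\end{prop}

The second says that the transmission problem loses no regularity, although the radius varies in space and the norms are pointwise.

\begin{prop}\label{proppress}
There is an absolute constant $\sigma_*\in\,]0,1]$ such that, if $\sigma_0\leq\sigma_*$, then
$$
\|\cR G\|_Y\leq C\|G\|_Y .
$$
\end{prop}

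\subsection{Proof of Theorem \ref{th3} assuming the two propositions}\label{fixed}
We take $\sigma_0=\min(\sigma_*,R/2)$ and use a contraction argument for $\zeta=(\zeta_+,\zeta_-)$, in the norm
$$
\|\zeta\|=\|\zeta_+\|_{w_+,0}+\|\zeta_-\|_{w_-,0}.
$$
Since $\sigma\leq R/2$ and $(n+1)^3\leq C2^n$, the functions $\zeta^{\rm lin}_\pm=\zeta^0_\pm(y\pm te_1)$ and $K^{\rm lin}=\nabla H_0(y-te_1)$ satisfy
$$
\|\zeta^{\rm lin}\|+\|K^{\rm lin}\|_{1,0}\leq C_0\e .
$$
Let $\mathcal B$ be the ball $\|\zeta\|\leq2C_0\e$. No constraint is imposed on its elements. Below, Lipschitz constants refer to the dependence on $\zeta\in\mathcal B$, and $\e_0$ is assumed small enough.

\emph{Step 1: the coefficients.} Given $\zeta\in\mathcal B$, we define $K$ by
\begin{equation}\label{defK}
L_+K=(\nabla'\zeta_{+,3},\,-\dive'\zeta_+'),\qquad K|_{t=0}=\nabla H_0 .
\end{equation}
By Lemma \ref{lemprod} and \eqref{weights}, the right-hand side is bounded in the norm $\|\cdot\|_{L_+\theta,1}$ by $C\|\zeta\|$. Proposition \ref{propgain} with $w=1$ gives $\|K\|_{1,0}\leq C\e$, and the affine map $\zeta\mapsto K$ has Lipschitz constant $C$. We define $J$, $A$ and $F_\pm$ from $\zeta$ and this $K$.

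The functions $J^{-1}-1$ and $A-\Id$ are convergent power series in $K$ with no constant term. By Lemma \ref{lemprod}, their norms $\|\cdot\|_{1,0}$ are at most $C\e$, with Lipschitz constant $C$. The same lemma and \eqref{defF} give
$$
\|F_\pm\|_{w_+w_-,1}\leq C\e^2,\quad\text{with Lipschitz constant }C\e .
$$

\emph{Step 2: the pressure.} Multiplication by $A-\Id$ has norm at most $C\|A-\Id\|_{1,0}\leq C\e$ on $Y$. By Proposition \ref{proppress} and \eqref{embed}, we may define
$$
E=-\bigl(\Id+\cR(A-\Id)\bigr)^{-1}\cR F_+
$$
by a Neumann series in $Y$. It satisfies the last line of $(S)$, and $\|E\|_Y\leq C\e^2$. The resolvent identity shows that its Lipschitz constant is at most $C\e$. Hence
\begin{equation}\label{source}
\|F_\pm+AE\|_{\omega,1}\leq C\e^2,\quad\text{with Lipschitz constant }C\e .
\end{equation}

\emph{Step 3: the fixed point.} We define $\cT\zeta$ by
$$
L_\mp(\cT\zeta)_\pm=-F_\pm-AE,\qquad(\cT\zeta)_\pm|_{t=0}=\zeta^0_\pm .
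$$
As $\omega\leq w_\pm L_\mp\theta$ and $L_\mp w_\pm=0$, Proposition \ref{propgain} and \eqref{source} give $\|\cT\zeta\|\leq C_0\e+C\e^2$, and $\cT$ has Lipschitz constant $C\e\leq1/2$. Thus $\cT$ has a unique fixed point $\zeta$ in $\mathcal B$.

\emph{Step 4: the constraints.} By Lemma \ref{lemR} we have $\dive(F_++AE)=0$. Since $\dive F_-=\dive F_+$, we get $L_\mp\dive\zeta_\pm=0$. So $\dive\zeta_\pm=0$ by \eqref{constraint}.

Define $H$ by $L_+H=\zeta_{+,3}$ and $H|_{t=0}=H_0$. Then $|H|\leq C\e$, because $w_+\leq L_+\theta$. Since $\partial_3\zeta_{+,3}=-\dive'\zeta_+'$, the gradient of $H$ solves \eqref{defK}, and therefore $\nabla H=K$. The fields $F_+$ and $F_-$ have the same third component, so
$$
L_+(\zeta_{+,3}-2\partial_1H-\zeta_{-,3})=L_-\zeta_{+,3}-L_+\zeta_{-,3}=0 .
$$
The bracket vanishes at $t=0$ by \eqref{constraint}, hence at all times. This says that $L_-H=\zeta_{-,3}$, and $(S)$ is satisfied.

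The bounds \eqref{bound3} hold with $R_1=\sigma_0e^{-\theta_*}$, and \eqref{source3} follows from \eqref{source} and \eqref{rmax}. The last assertion is obtained by integrating \eqref{source3} along characteristics. This proves Theorem \ref{th3}. \qed

\smallskip
Conversely, consider a solution of $(S)$ with the same data and with $\zeta\in\mathcal B$. Then $\nabla H$ solves \eqref{defK}, and the equation for $E$ has only one solution in $L^p$. So $\zeta$ is a fixed point of $\cT$, and the solution is unique in $\mathcal B$.

\section{Products and the gain of one derivative}

\begin{proof}[Proof of Lemma \ref{lemprod}]
Let $n=|\alpha|$. We use the Leibniz formula, and the fact that the coefficients $\binom\alpha\gamma$ with $|\gamma|=m$ add up to $\binom nm$. This gives
$$
|\partial^\alpha(fg)|\leq\|f\|_{w,0}\|g\|_{w',k}\,ww'\,n!\,\sigma^{-n}\sum_{m=0}^n(m+1)^{-3}(n-m+1)^{k-3}.
$$
Splitting the sum at $m=n/2$ shows that it is at most $C(n+1)^{k-3}$. The second inequality follows from
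$$
(n+1)!\,(n+2)^{-3}\sigma^{-n-1}\leq\sigma_0^{-1}e^{\theta_*}\,n!\,(n+1)^{-2}\sigma^{-n}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{propgain}]
Fix $(t,y)$, and let $\vartheta(s)$ be the value of $\theta$ at time $s$ on the characteristic of $L$ through this point. Then $\dot\vartheta=L\theta>0$, while $w$ and $y_3$ are constant on the characteristic. As $\partial^\alpha$ commutes with $L$, we have almost everywhere
$$
|\partial^\alpha f(t,y)|\leq\|g\|_{wL\theta,1}\,w(t,y)\,n!\,(n+1)^{-3}\sigma_0^{-n}\int_0^t(n+1)\,\dot\vartheta(s)\,e^{n\vartheta(s)}\,ds .
$$
The integral is at most $2e^{n\theta(t,y)}$ if $n\geq1$, and at most $\theta_*$ if $n=0$.
\end{proof}

\section{The action of a variable radius on the pressure}

We first prove Lemma \ref{lemR}, and then Proposition \ref{proppress}. The decay at infinity comes from a weighted $L^p$ estimate. Analyticity is local: the derivatives of order $n$ are estimated on balls of radius $1/n$, on which $\sigma^{-n}$ is essentially constant. This use of small balls goes back to Morrey and Nirenberg \cite{mn}.

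\begin{proof}[Proof of Lemma \ref{lemR}]
The entries of $\Q$ are products of two Riesz transforms, which gives the $L^p$ bound. The operator $\Q$ commutes with $\Sigma$. Hence
$$
\Q(G+\Sigma G)=\nabla\chi_{\rm e}\qquad\text{and}\qquad\Q\bigl(\rho G-\Sigma(\rho G)\bigr)=\nabla\chi_{\rm o},
$$
where $\chi_{\rm e}$ is even in $y_3$ and $\chi_{\rm o}$ is odd. Both are continuous, since $p>3$. Using $\Sigma(\rho G)=(1-\rho)\Sigma G$, we write
$$
\cR G-G=(1-\rho)V_{\rm e}+V_{\rm o},\qquad V_{\rm e}=\nabla\chi_{\rm e}-G-\Sigma G,\quad V_{\rm o}=\nabla\chi_{\rm o}-\rho G+\Sigma(\rho G).
$$
The fields $V_{\rm e}$ and $V_{\rm o}$ are divergence free, and $\Sigma V_{\rm e}=V_{\rm e}$. For a test function $\varphi$, we have
$$
\int_{y_3>0}V_{\rm e}\cdot\nabla\varphi\,dy=\frac12\int_{\R^3}V_{\rm e}\cdot\nabla\bigl(\varphi(y',|y_3|)\bigr)\,dy=0 .
$$
So ${\bf 1}_{y_3>0}V_{\rm e}$ is divergence free, and so is $(1-\rho)V_{\rm e}$.

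The assertion on the curl is clear from \eqref{defR}. Finally $\rho(1-\rho)=\rho_1\rho_2$ is constant and $\chi_{\rm o}$ vanishes for $y_3=0$. Thus $P=\rho_1\rho_2\chi_{\rm e}+\rho\chi_{\rm o}$ has the required properties.
\end{proof}

\begin{lemma}\label{lemLp}
For all $t\geq0$, we have $\|\omega^{-1}\Q G\|_{L^p}\leq C\|\omega^{-1}G\|_{L^p}$, where $C$ depends only on $a$ and $p$.
\end{lemma}

\begin{proof}
By a theorem of Stein \cite{stein}, the Riesz transforms are bounded on $L^p(\R^3,|y|^{sp}dy)$ for $0\leq s<3(1-1/p)$. Adding the unweighted estimate and translating, we obtain
$$
\|r_\pm^s\,\Q G\|_{L^p}\leq C\|r_\pm^sG\|_{L^p}.
$$
By \eqref{defp}, this applies to $s=\nu$ and $s=a+\nu$. By linearity and symmetry we may assume that $G$ is supported in $\{y_1\geq0\}$, where $r_{\min}=r_-$. Put $W=\jb t^ar_-^\nu+r_-^{a+\nu}$. By \eqref{rmax}, we have $\omega^{-1}\leq CW$ everywhere, and $W\leq C\omega^{-1}$ on the support of $G$. Hence
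$$
\|\omega^{-1}\Q G\|_{L^p}\leq C\|W\Q G\|_{L^p}\leq C\|WG\|_{L^p}\leq C\|\omega^{-1}G\|_{L^p}.\qedhere
$$
\end{proof}

The next estimate needs no regularity of the source in the normal variable.

\begin{lemma}\label{lemlocal}
Let $D_r\subset\R^3$ be a ball of radius $r$, and $D_{r/2}$ the concentric ball of radius $r/2$. If $\Delta q=\dive G$ in $D_r$ in the sense of distributions, and if the right-hand side below is finite, then
$$
\|\nabla q\|_{L^\infty(D_{r/2})}\leq C_1\Bigl(r^{-1}\|q\|_{L^\infty(D_r)}+\sum_{i=0}^2r^i\|\nabla'^{\,i}G\|_{L^\infty(D_r)}\Bigr),
$$
where $C_1$ is an absolute constant.
\end{lemma}

\begin{proof}
We may assume that the ball is centered at the origin. Let $g(y)=\int_0^{y_3}G_3(y',s)\,ds$ and $v=q-g$. Then $\Delta v=\dive'G'-\Delta'g$. In $L^\infty(D_r)$, we have
\begin{gather*}
\|g\|\leq r\|G\|,\qquad\|\nabla g\|\leq\|G\|+r\|\nabla'G\|,\\
\|\Delta v\|\leq2\|\nabla'G\|+2r\|\nabla'^{\,2}G\|.
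\end{gather*}
It remains to apply the interior gradient estimate for the Poisson equation,
$$
\|\nabla v\|_{L^\infty(D_{r/2})}\leq C\bigl(r^{-1}\|v\|_{L^\infty(D_r)}+r\|\Delta v\|_{L^\infty(D_r)}\bigr).
$$
This is \cite[Theorem 3.9]{gt}; it extends to bounded $v$ with bounded $\Delta v$ by mollification.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proppress}]
The time is a fixed parameter in this proof. We put $\Lambda_n=\omega\,n!\,(n+1)^{-2}\sigma^{-n}$, and we call $\alpha$ tangential if $\alpha_3=0$.

\emph{Step 1: tangential derivatives of $\Q G$.} Assume that $\|\omega^{-1}G\|_{L^p}\leq1$ and that $|\partial^\alpha G|\leq\Lambda_{|\alpha|}$ for all tangential $\alpha$. Write $\Q G=\nabla\chi$, so that $\Delta\chi=\dive G$. We claim that, for some constant $M$,
\begin{equation}\label{induction}
|\nabla\partial^\alpha\chi|\leq M\Lambda_n\qquad\text{for all tangential $\alpha$ of length $n$}.
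\end{equation}
We argue by induction on $n$, on balls of radius $r=1/\max(n,1)$. The function $\log\omega$ is $3$-Lipschitz in $y$, and $|\nabla\theta|\leq1$. Hence, for $m\leq n+2$, the values of $\Lambda_m$ on such a ball differ from the value at the center by a factor of at most $e^6$. Moreover, by the definition of $\Lambda_n$,
\begin{equation}\label{ratios}
r^i\Lambda_{n+i}\leq C\Lambda_n\ \ (0\leq i\leq2),\qquad\text{and}\qquad n\Lambda_{n-1}\leq4\sigma_0\Lambda_n\ \ (n\geq1).
\end{equation}

For $n=0$, take a unit ball with center $c$ and $q=\chi-\chi(c)$. Morrey's inequality and Lemma \ref{lemLp} give
$$
\|q\|_{L^\infty(D_1)}\leq C\|\nabla\chi\|_{L^p(D_1)}\leq C\omega(c).
$$
Lemma \ref{lemlocal} and \eqref{ratios} then yield $|\nabla\chi|\leq C_2\Lambda_0$.

Let $n\geq1$, and assume \eqref{induction} at order $n-1$. The function $q=\partial^\alpha\chi$ is a first derivative of a tangential derivative of order $n-1$ of $\chi$. So $|q|\leq M\Lambda_{n-1}$, and also $\Delta q=\dive\partial^\alpha G$. Lemma \ref{lemlocal} and \eqref{ratios} give
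$$
|\nabla\partial^\alpha\chi|\leq\bigl(4e^{12}C_1\sigma_0M+C_3\bigr)\Lambda_n ,
$$
where $C_3$ depends on $\sigma_0$ but not on $n$ or $M$. We choose $\sigma_*\leq1$ such that $4e^{12}C_1\sigma_*\leq1/2$, and $M=\max(C_2,2C_3)$. This proves \eqref{induction}.

\emph{Step 2: tangential derivatives of $\cR G$.} Let $\|G\|_Y\leq1$ and $V=\cR G$. The weights are even in $y_3$. Hence $\Sigma$ and the multiplications by $\rho$ and $1-\rho$ preserve the two bounds assumed in Step 1. By \eqref{defR}, Lemma \ref{lemLp} and Step 1,
$$
\|\omega^{-1}V\|_{L^p}\leq C\qquad\text{and}\qquad|\partial^\alpha V|\leq C\Lambda_{|\alpha|}\quad\text{for tangential }\alpha .
$$

\emph{Step 3: normal derivatives.} Let $M_m$ be the smallest constant such that $|\partial^\alpha V|\leq M_m\Lambda_{|\alpha|}$ for all $\alpha$ with $\alpha_3=m$. We know that $M_0\leq C$. On $\R^2\times I$, Lemma \ref{lemR} gives
$$
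\partial_3V'=\nabla'V_3,\qquad\partial_3V_3=\partial_3G_3+\dive'(G'-V').
$$
Let $\alpha_3=m\geq1$, and apply $\ell\,\partial^{\alpha-e_3}$ to these identities. The derivatives of $V$ on the right have total order $|\alpha|$ and normal order $m-1$. As $\ell\leq1/4$, we get
$$
M_m\leq1+2\ell(1+M_{m-1})\leq\tfrac32+\tfrac12M_{m-1}.
$$
Thus $M_m\leq\max(M_0,3)$ for all $m$, and the proposition is proved.
\end{proof}

\section{Return to the physical variables}\label{physical}

In this section we prove Theorem \ref{th1}. We first check that solutions of $(S)$ give solutions of the original equations, and then construct the coordinates at the initial time.

\subsection{From the system $(S)$ to the physical equations}
Consider a solution given by Theorem \ref{th3}. For small $\e_0$, the map $\Psi(t,\cdot)$ is bi-Lipschitz, with Jacobian $J\in[1/2,2]$. We define
$$
z_\pm=\cM^{-1}\zeta_\pm,\qquad u=\tfrac12(z_++z_-),\qquad b=e_1+\tfrac12(z_+-z_-),\qquad B=\beta b .
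$$
By Lemma \ref{lemR}, we have $\rho E=\nabla_yP$ for a continuous function $P$. We use the same letters for functions of $y$ and for their images under $\Psi$.

\begin{lemma}\label{lemback}
In the sense of distributions in $(t,x)$, we have $\dive u=\dive B=0$ and
\begin{gather*}
\partial_t\rho+\dive(\rho u)=0,\qquad\partial_tB+\sum_{j=1}^3\partial_j(u_jB-B_ju)=0,\\
\partial_t(\rho u)+\sum_{j=1}^3\partial_j(\rho u_ju-B_jB)+\nabla P=0 .
\end{gather*}
\end{lemma}

\begin{proof}
Let $Z_\pm=u\pm b$ and $D_\pm=L_\pm+z'_\pm\cdot\nabla'_y$. The second line of $(S)$ gives
\begin{equation}\label{kin}
D_\pm H=z_{\pm,3},\qquad L_\pm J=-\dive'\zeta'_\pm=-\dive'(Jz_\pm').
\end{equation}
By $(S)$ and \eqref{bound3}, the functions $\zeta_\pm$ and $K$ have bounded derivatives in $(t,y')$. Differentiating $\zeta_\pm=\cM z_\pm$, we find
$$
\cM D_\mp z_\pm=L_\mp\zeta_\pm+\bigl(z_\pm'\dive'\zeta_\mp',\ z_\pm'\cdot\nabla'\zeta_{\mp,3}\bigr)+\cM(z_\mp'\cdot\nabla'z_\pm).
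$$
Since $z_{\pm,3}=\zeta_{\pm,3}+z'_\pm\cdot\nabla'H$, we have
$$
\cM(z_\mp'\cdot\nabla'z_\pm)=\Bigl(\zeta'_\mp\cdot\nabla'z'_\pm,\ \ z'_\mp\cdot\nabla'\zeta_{\pm,3}+\sum_{j,k=1}^2z_{\mp,j}z_{\pm,k}\partial_j\partial_kH\Bigr).
$$
Comparing with \eqref{defF}, we obtain $\cM D_\mp z_\pm=L_\mp\zeta_\pm+F_\pm=-AE$. In other words,
\begin{equation}\label{mom}
D_+z_-=D_-z_+=-(D\Psi)^{-T}E,\qquad\text{with}\quad\rho\,(D\Psi)^{-T}E=\nabla_xP .
\end{equation}

Let $\varphi(t,x)$ be a test function. The first identity in \eqref{kin} shows that
$$
D_\pm(\varphi\circ\Psi)=(\partial_t\varphi+Z_\pm\cdot\nabla_x\varphi)\circ\Psi .
$$
The second shows that $D_\pm$ is skew symmetric for the measure $J\,dy\,dt=dx\,dt$. Hence, if $f$ is bounded together with its derivatives in $(t,y')$,
$$
\partial_tf+\dive_x(fZ_\pm)=D_\pm f\quad\text{in the sense of distributions}.
$$
The choices $f=1$, $\rho$ and $\beta$ give the divergence conditions and the equation for $\rho$. We next take $f=\rho Z_\mp$ and add the two identities; by \eqref{mom} this gives the momentum equation. Finally we take $f=\beta Z_\mp$ and subtract them, which gives the equation for $B$.
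\end{proof}

\subsection{Magnetic coordinates at the initial time}

\begin{lemma}\label{lemdata}
Under the assumptions of Theorem \ref{th1}, there is a function $H_0$ with $H_0(\cdot,0)=h_0$ such that $H_0$ and the Piola transforms $\zeta^0_\pm$ of $u_0\pm(b_0-e_1)$ satisfy \eqref{constraint}. They also satisfy \eqref{small}, with $C\e$ in place of $\e$, for $I=\R\setminus\{0\}$, $\ell=1/4$ and $R=\delta/8$. If $\rho_2=0$, this holds after extension to the upper half space.
\end{lemma}

\begin{proof}
We work in one fluid $\Omega_j(0)$, with the holomorphic extension of $b_0$. We parametrize its field lines by $x_1=s$, solving for $\gamma=(\gamma_2,\gamma_3)$ the equation
$$
\partial_s\gamma=\frac{(b_{0,2},b_{0,3})}{b_{0,1}}(s,\gamma),\qquad\gamma(0,c)=\bigl(c_2,\,c_3+h_0(0,c_2)\bigr).
$$
The right-hand side is holomorphic in $U_j^\delta$ and bounded by $2\e\jb{\mathrm{Re}\,s}^{-a}$. By Cauchy's inequalities, its derivatives obey a similar bound in a smaller domain. We apply Picard's iteration, integrating from $0$ to $\mathrm{Re}\,s$ and then to $s$. As $a>1$, for small $\e$ it gives a solution which is holomorphic for $(s,c)\in U_j^{3\delta/4}$, with $|\gamma-c|\leq C\e$.

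By Cauchy's inequalities and the contraction principle, the equation $\gamma_2(y_1,c_2,y_3)=y_2$ has a solution $c_2(y)$ which is holomorphic in $U_j^{\delta/2}$, with $|c_2-y_2|\leq C\e$. We set
$$
H_0(y)=\gamma_3\bigl(y_1,c_2(y),y_3\bigr)-y_3 .
$$
This function is real for real $y$, and $|H_0|\leq C\e$ in $U_j^{\delta/2}$. The field lines which start on the interface stay on it, so $H_0(y',0)=h_0(y')$ from both sides. Thus $\Psi(0,\cdot)$ maps the two half spaces onto the two fluid domains.

Each surface $y_3=\text{constant}$ is a union of field lines, so $b_0'\cdot\nabla'H_0=b_{0,3}$ at the point $\Psi(0,y)$. This is the second condition in \eqref{constraint}. By the Piola identity, $\zeta^0_\pm$ is divergence free in each half space. Its third component on $\{y_3=0\}$ equals $u_0\cdot N\pm\partial_1h_0$, which has no jump. So the first condition holds in $\R^3$.

In $U_j^{\delta/4}$, the functions $\nabla H_0$ and $\zeta^0_\pm$ are holomorphic, and are bounded by $C\e$ and $C\e\jb{\mathrm{Re}\,y}^{-a}$ respectively. Cauchy's inequalities give \eqref{small}.

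If $\rho_2=0$, we extend $H_0$ and $\zeta^0_{\pm,3}$ as even functions of $y_3$, and the first two components of $\zeta^0_\pm$ as odd functions. This preserves \eqref{constraint} and the bounds.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
We apply Theorem \ref{th3} to the data of Lemma \ref{lemdata}, and we set $h=H|_{y_3=0}$. If $\rho_2=0$, we discard the fields in the upper half space.

By \eqref{bound3}, the functions $\zeta_\pm$, $H$ and $E$ are analytic in $y$ up to the boundary of each half space. By $(S)$, the functions $\zeta_\pm$, $K$ and their space derivatives are Lipschitz in time on each half space. So $A$ is continuous in time with values in $L^\infty$. Since $|F_+|\leq Cw_+w_-$, the field $F_+$ is continuous in time with values in $L^p$. The last line of $(S)$ shows that the same is true of $E$. As the space derivatives of $E$ are bounded, $E$ is continuous in $(t,y)$ on each closed half space.

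It follows that $u$ and $B$ are of class $C^1$ up to the interface, and that the equations of Lemma \ref{lemback} hold pointwise in each fluid. Letting $y_3$ tend to $0$ in the first identity of \eqref{kin}, we get $\partial_th=(u\pm b)\cdot N$ on both sides. This gives the two kinematic conditions. The condition on the pressure comes from Lemma \ref{lemR}. The bounds \eqref{mainbound} follow from \eqref{bound3}, since $|x-y|\leq C\e$.

It remains to prove \eqref{scat}. We have $(\partial_t^2-\partial_1^2)h=g$, where $g$ is the trace from below of $L_+\zeta_{-,3}$. Put $\Gamma(t,x')=\int_{-\infty}^{x_1}g(t,s,x_2)\,ds$. By \eqref{source3}, we have $|\Gamma|\leq C\e^2\jb t^{-a}$. D'Alembert's formula reads
$$
h=h^{\rm lin}+\frac12\int_0^t\bigl(\Gamma(s,x_1+t-s,x_2)-\Gamma(s,x_1-t+s,x_2)\bigr)\,ds ,
$$
where $h^{\rm lin}$ is the free wave with the same data. Since $|\partial_th(0,x')|\leq C\e\jb{x_1}^{-a}$, this free wave is the sum of a bounded function of $(x_1+t,x_2)$ and a bounded function of $(x_1-t,x_2)$. The integral has the same form once it is extended to $[0,\infty[$, and this extension changes it by at most $C\e^2\jb t^{1-a}$. Theorem \ref{th1} is proved. \qed

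\section{The limit of thin layers}

In this section we prove Theorem \ref{th2}. The functions $\rho$ and $\beta$ are now constant, so the choice $I=\R$ is allowed. We use the fact that the constraints \eqref{constraint} are linear.

Let $(H_0,\zeta^0)$ be given by Lemma \ref{lemdata}. Let $\phi(s)=\pi^{-1/2}e^{-s^2}$. For $\ell\leq1/4$, we define $(H_0^\ell,\zeta^{0,\ell})$ by convolution in $y_3$ with $\ell^{-1}\phi(\cdot/\ell)$. These data still satisfy \eqref{constraint}. Cauchy's formula gives $\int\jb s^a|\phi^{(m)}(s)|\,ds\leq Cm!$. Putting the normal derivatives on the kernel, we obtain
$$
|\partial^\alpha\zeta^{0,\ell}_\pm|\leq C\e\,(\alpha_1+\alpha_2)!\,\alpha_3!\,R^{-\alpha_1-\alpha_2}\jb y^{-a}\leq C\e\,|\alpha|!\,R^{-|\alpha|}\jb y^{-a}.
$$
The same bound holds for $\nabla H_0^\ell$, without the factor $\jb y^{-a}$. So \eqref{small} holds for $I=\R$ and this value of $\ell$, with $C\e$ in place of $\e$. Theorem \ref{th3} and Lemma \ref{lemback} provide global solutions which are analytic on $\R^3$ and satisfy the first bound in \eqref{mainbound} uniformly in $\ell$.

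Let $\cT^\ell$ and $\cT$ be the maps of Section \ref{fixed} for the two sets of data. In what follows, convergence means convergence in $L^1_{loc}([0,\infty[\times\R^3)$ as $\ell\to0$. We claim that if $\eta^\ell$ and $\eta$ lie in the corresponding balls and $\eta^\ell\to\eta$, then $\cT^\ell\eta^\ell\to\cT\eta$.

Indeed, all tangential derivatives of $\eta^\ell$ are bounded uniformly in $\ell$, so they converge by interpolation in $y'$. By \eqref{defK}, the functions $K^\ell$ and their tangential derivatives converge, and hence so do $A^\ell$ and $F^\ell_\pm$. We have $|F^\ell_\pm|\leq Cw_+w_-$, and the matrices $A^\ell$ are uniformly bounded. By dominated convergence, $F_+^\ell-F_+$ and $(A^\ell-A)E$ tend to $0$ in $L^p([0,T]\times\R^3)$ for every $T$. Now
$$
E^\ell-E=-\cR\bigl(F_+^\ell-F_++(A^\ell-A)E\bigr)-\cR\bigl((A^\ell-\Id)(E^\ell-E)\bigr).
$$
The last term is absorbed by the left-hand side, because $\|A^\ell-\Id\|_{L^\infty}\leq C\e$. So $E^\ell\to E$, and the claim follows by integrating along characteristics.

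By induction, $(\cT^\ell)^k(0)\to\cT^k(0)$ for each $k$. These iterates lie within $C2^{-k}$ of the fixed points in $L^\infty$, uniformly in $\ell$. Therefore $\zeta^\ell\to\zeta$. As above, $K^\ell\to K$, and so $z^\ell_\pm\to z_\pm$ in the variables $(t,y)$.

Finally, the functions $H^\ell$ converge to $H$ and are uniformly Lipschitz in $(t,y)$. Hence $\Psi^\ell$ and its inverse converge locally uniformly, with Jacobians in $[1/2,2]$. Approximating $z_\pm$ in $L^1_{loc}$ by continuous functions, we conclude that
$$
z^\ell_\pm\circ(\Psi^\ell)^{-1}\to z_\pm\circ\Psi^{-1}.
$$
This proves Theorem \ref{th2}. \qed

\begin{thebibliography}{99}

\bibitem{alihunter} G. Al\`i and J. K. Hunter, Nonlinear surface waves on a tangential discontinuity in magnetohydrodynamics, {\it Quarterly of Applied Mathematics}, {\bf 61}, 2003, pages 451--474.

\bibitem{alinhac} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, {\it Inventiones Mathematicae}, {\bf 145}, 2001, pages 597--618.

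\bibitem{bss} C. Bardos, C. Sulem and P.-L. Sulem, Longtime dynamics of a conductive fluid in the presence of a strong magnetic field, {\it Transactions of the American Mathematical Society}, {\bf 305}, 1988, pages 175--191.

\bibitem{cai} Y. Cai, Global nonlinear stability of the plasma-vacuum free boundary problem for the 2D ideal incompressible MHD, arXiv:2609.10009, 2026.

\bibitem{cailei0} Y. Cai and Z. Lei, Global well-posedness of the incompressible magnetohydrodynamics, {\it Archive for Rational Mechanics and Analysis}, {\bf 228}, 2018, pages 969--993.

\bibitem{cailei} Y. Cai and Z. Lei, Global current-vortex sheets in the two-dimensional ideal incompressible MHD, preprint.

\bibitem{chemin} J.-Y. Chemin, Le syst\`eme de Navier-Stokes incompressible soixante dix ans apr\`es Jean Leray, {\it S\'eminaires et Congr\`es}, {\bf 9}, 2004, pages 99--123.

\bibitem{cgp} J.-Y. Chemin, I. Gallagher and M. Paicu, Global regularity for some classes of large solutions to the Navier-Stokes equations, {\it Annals of Mathematics}, {\bf 173}, 2011, pages 983--1012.

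\bibitem{cmst} J.-F. Coulombel, A. Morando, P. Secchi and P. Trebeschi, A priori estimates for 3D incompressible current-vortex sheets, {\it Communications in Mathematical Physics}, {\bf 311}, 2012, pages 247--275.

\bibitem{cs} J.-F. Coulombel and P. Secchi, Nonlinear compressible vortex sheets in two space dimensions, {\it Annales Scientifiques de l'\'Ecole Normale Sup\'erieure}, {\bf 41}, 2008, pages 85--139.

\bibitem{efm} A. Enciso, A. J. Fern\'andez and D. Meyer, Vortex-sheet desingularization for three-dimensional ideal fluids, arXiv:2607.19233, 2026.

\bibitem{gt} D. Gilbarg and N. S. Trudinger, {\it Elliptic Partial Differential Equations of Second Order}, second edition, Springer, 1983.

\bibitem{guwang} X. Gu and Y. Wang, On the construction of solutions to the free-surface incompressible ideal magnetohydrodynamic equations, {\it Journal de Math\'ematiques Pures et Appliqu\'ees}, {\bf 128}, 2019, pages 1--41.

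\bibitem{haoluo} C. Hao and T. Luo, Ill-posedness of free boundary problem of the incompressible ideal MHD, {\it Communications in Mathematical Physics}, {\bf 376}, 2020, pages 259--286.

\bibitem{hxy} L.-B. He, L. Xu and P. Yu, On global dynamics of three dimensional magnetohydrodynamics: nonlinear stability of Alfv\'en waves, {\it Annals of PDE}, {\bf 4}, 2018.

\bibitem{mn} C. B. Morrey and L. Nirenberg, On the analyticity of the solutions of linear elliptic systems of partial differential equations, {\it Communications on Pure and Applied Mathematics}, {\bf 10}, 1957, pages 271--290.

\bibitem{pierre} O. Pierre, Analytic current-vortex sheets in incompressible magnetohydrodynamics, {\it Journal of Mathematical Fluid Mechanics}, {\bf 20}, 2018, pages 1269--1315.

\bibitem{stein} E. M. Stein, Note on singular integrals, {\it Proceedings of the American Mathematical Society}, {\bf 8}, 1957, pages 250--254.

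\bibitem{ssbf} C. Sulem, P.-L. Sulem, C. Bardos and U. Frisch, Finite time analyticity for the two and three dimensional Kelvin-Helmholtz instability, {\it Communications in Mathematical Physics}, {\bf 80}, 1981, pages 485--516.

\bibitem{swz} Y. Sun, W. Wang and Z. Zhang, Nonlinear stability of the current-vortex sheet to the incompressible MHD equations, {\it Communications on Pure and Applied Mathematics}, {\bf 71}, 2018, pages 356--403.

\bibitem{syro} S. I. Syrovatskii, The stability of tangential discontinuities in a magnetohydrodynamic medium, {\it Zhurnal Eksperimental'noi i Teoreticheskoi Fiziki}, {\bf 24}, 1953, pages 622--629.

\bibitem{wangxin} Y. Wang and Z. Xin, Global well-posedness of free interface problems for the incompressible inviscid resistive MHD, {\it Communications in Mathematical Physics}, {\bf 388}, 2021, pages 1323--1401.

\bibitem{weizhang} D. Wei and Z. Zhang, Global well-posedness of the MHD equations in a homogeneous magnetic field, {\it Analysis and PDE}, {\bf 10}, 2017, pages 1361--1406.

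\end{thebibliography}
\end{document}
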